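# Nilpotent varieties of trees and the $p$-rank strata of hyperelliptic curves

Claude

*Autonomous unpublished manuscript*

## Abstract

In 2011, J. Achter and R. Pries asked for the number of irreducible components of the moduli space $\mathcal H_g^f$ of hyperelliptic curves of genus $g$ and $p$-rank $f$ in odd characteristic $p$. Recent computations led to the prediction that the number of components of $\mathcal H_3^0$ tends to infinity with $p$.

We prove that $\mathcal H_g^f$ is irreducible for all odd $p$, all $g\ge3$ and all $0\le f\le g$, even after the Weierstrass points are labelled. So the prediction is false. We first attach to each tree a variety of symmetric matrices that are nilpotent as $p$-linear maps. We show that it is irreducible unless the tree is a path with an even number of vertices. These varieties are then identified with tangent cones of the $p$-rank zero stratum.

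The same analysis gives the generic $a$-number and Newton polygon of $\mathcal H_g^f$, and of every component of the $p$-rank strata of $\mathcal M_g$.

# 1. Introduction

The Lie algebra of the Jacobian of a curve in characteristic $p$ is an abelian restricted Lie algebra. Its $p$-th power map is the Hasse–Witt operator, and the dimension of its maximal torus is the $p$-rank. The locus of curves of $p$-rank zero is therefore a kind of nilpotent variety, and we study it as one.

We work over an algebraically closed field $k$ of characteristic $p>0$. Whenever hyperelliptic curves are involved, $p$ is odd. Put $[j]=1+p+\dots+p^{j-1}$ and $[0]=0$. "Component" always means irreducible component.

## 1.1. The $p$-rank strata

Let $\mathcal M_g^f$ and $\mathcal H_g^f$ be the moduli stacks of smooth curves, respectively smooth hyperelliptic curves, of genus $g$ and $p$-rank $f$. Their dimensions were found by C. Faber and G. van der Geer [FG04] and by D. Glass and R. Pries [GP05]. Achter and Pries [AP08, AP11] described their degenerations and monodromy one component at a time. They singled out $\mathcal H_3^0$ as a difficult base case.

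The stratum $\mathcal H_g^f$ is known to be irreducible when $f=g$, and when $g=2$ and $f=1$. The number of components of $\mathcal H_2^0$ grows with $p$ [KO87]. T. Bouchet, E. Davis, S. Groen, Z. Porat and B. York investigated other cases by computer [BDGPY, §5]. They predicted that the number of components of $\mathcal H_3^0$ also tends to infinity. They asked whether this happens for $\mathcal H_g^0$ in every genus (Question 5.4), and whether $\mathcal H_g^f$ is always irreducible for $f\ge1$ (Question 5.2).

Let $\nu_g^f$ be the lowest symmetric Newton polygon of height $2g$ and $p$-rank $f$. If $g-f\ge3$, its slopes other than $0$ and $1$ are $1/(g-f)$ and $1-1/(g-f)$. A generic curve of $p$-rank $f<g$ is expected to have $a$-number $1$ and Newton polygon $\nu_g^f$; see [AP14] and [Pr25, Question 9.9]. For $\mathcal M_g^f$ this is known when $f\ge g-3$ [Pr09, AP14]. For $\mathcal H_3^0$ the Newton polygon was found by F. Oort [O91].

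## 1.2. Nilpotent varieties

C. Chen [C19, Chapter 4], following A. Premet [P91], proved that the nilpotent variety of the minimal $p$-envelope of the Zassenhaus algebra is irreducible. The method has three parts:

- equidimensionality;
- an explicit description of the regular nilpotent elements;
- a linear subspace that meets a given cone only at $0$, found with the help of a diagonalizable automorphism of finite order.

We carry the viewpoint of nilpotent varieties over to Hasse–Witt matrices, where some similar ingredients appear. The subspace consists of the diagonal matrices and gives equidimensionality, while a finite diagonal group permutes the components. No large automorphism group is available to produce normal forms. We replace it by an induction on the leaves of a tree.

## 1.3. Some useful theorems

Let $X_g$ be the stack of stable hyperelliptic curves of compact type and genus $g$, with the $2g+2$ smooth ramification points labelled. It is smooth of dimension $2g-1$. The components of such a curve have positive genus and meet at ramification points. Let $X_g^f\subset X_g$ be the closed locus where the $p$-rank is at most $f$.

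**Theorem 1.1** (Dimension theorem). *Let $Y\to W$ be a morphism of smooth varieties or Deligne–Mumford stacks, and let $Z\subset W$ be closed of pure codimension $c$. Then every component of the preimage of $Z$ has codimension at most $c$.*

The usual proof, by the equations of the graph, also applies when $W$ is an affine space and $Y$ is the blow-up of $\operatorname{Spec}k[[x_1,\dots,x_d]]$ at its closed point.

**Theorem 1.2** ([GP05, Theorem 1]; [AP11, §3]). *For $g\ge2$, every component of $X_g^f$ has dimension $g-1+f$, and its generic point is a smooth curve of $p$-rank $f$. Every component contains a tree of $g$ elliptic curves, exactly $f$ of which are ordinary.*

**Theorem 1.3** ([O74, Lemma 1.6]). *In a family of abelian varieties over an irreducible variety, the locus where the $p$-rank is smaller than its generic value is empty or of pure codimension $1$.*

The Torelli map identifies $X_2$ with the moduli of principally polarized abelian surfaces with level $2$ structure, and $X_2^0$ with the supersingular locus.

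**Theorem 1.4** ([KO87]; [O01, §7]). *The curve $X_2^0$ is connected, and distinct components meet only at superspecial points.*

Write $\hat x$ for the Teichmüller lift of $x$.

**Theorem 1.5** ([N75]; [NO80]; [O00, §1]). *The universal equicharacteristic deformation of a superspecial principally polarized abelian variety of dimension $g$ has base $k[[T_{ij}]]$, with $T_{ij}=T_{ji}$. Its display has a basis $\varepsilon_1,\dots,\varepsilon_g,V\varepsilon_1,\dots,V\varepsilon_g$ with*
$$F\varepsilon_j=\sum_i\hat T_{ij}\,\varepsilon_i-V\varepsilon_j. \tag{1.1}$$

At a point with values in a perfect field, (1.1) describes the Dieudonné module. The $p$-rank is then the stable rank of the $p$-linear map with matrix $T$, and the $a$-number is the corank of $T$. For a product of polarized varieties we choose the basis factor by factor. The deformations that remain products are then exactly those for which $T$ is block diagonal.

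## 1.4. Overview of results

*Section 2.* For a tree $\Gamma$, let $N_\Gamma$ be the variety of nilpotent $p$-linear maps whose matrix is symmetric and supported on the vertices and edges of $\Gamma$.

**Theorem A** (see Theorem 2.9). *If $\Gamma$ is not a path with an even number of vertices, then $N_\Gamma$ is irreducible.*

*Section 3.* We compare $N_\Gamma$ with the $p$-rank zero locus near a tree of supersingular elliptic curves, and we compute Newton polygons there.

*Section 4.* We pass from these local results to the whole stratum.

**Theorem B** (see Theorem 4.3). *Let $p$ be odd, $g\ge3$ and $0\le f\le g$. Then $X_g^f$ and $\mathcal H_g^f$ are irreducible.*

**Theorem C** (see Theorem 4.4). *Let $g\ge3$ and $0\le f<g$. For odd $p$, the generic point of $\mathcal H_g^f$ has $a$-number $1$ and Newton polygon $\nu_g^f$. For every $p$, the same holds for each component of $\mathcal M_g^f$.*

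# 2. Nilpotent varieties of trees

## 2.1. Preliminaries

For a column vector $x$, let $x^{(p)}$ be the vector of $p$-th powers of its coordinates. Put $x\cdot y=\sum x_iy_i$, and write $\varepsilon_i$ for the standard basis vectors.

A $g\times g$ matrix $A$ over a perfect field defines the map $\varphi=\varphi_A:x\mapsto Ax^{(p)}$. Its *stable rank* is $\dim\operatorname{im}\varphi^g$. We call $A$ *nilpotent* if $\varphi^g=0$, and *regular nilpotent* if also $\varphi^{g-1}\ne0$. In the latter case a vector $e$ is *cyclic* if $w=\varphi^{g-1}e\neq0$. Then $e,\varphi e,\dots,\varphi^{g-1}e$ is a basis and $w$ spans $\ker\varphi$.

**Lemma 2.1.**

(i) *The nilpotent matrices form an irreducible closed cone $\mathcal N$ of codimension $g$ in $\operatorname{Mat}_g$.*

(ii) *Let $A$ be regular nilpotent, with $e,w$ as above. For $A'$ near $A$, write $\varphi_{A'}^ge=\sum_{j=1}^g\psi_j(A')\varphi_{A'}^{j-1}e$. Then $A'$ has stable rank at most $f$ if and only if $\psi_1=\dots=\psi_{g-f}=0$. The differentials at $A$ satisfy*
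$$\sum_j d\psi_j(B)\,\varphi^{j-1}e=Bw^{(p)} .$$

(iii) *If $A$ is symmetric, then $x^{(p)}\cdot\varphi y=y^{(p)}\cdot\varphi x$. If it is also regular nilpotent, then $\theta(e):=w^{(p)}\cdot e\ne0$. The coefficient of $e$ in the expansion of $x$ in the basis $(\varphi^je)$ is $w^{(p)}\cdot x/\theta(e)$.*

**Proof.** (i) The formula $\varphi_{cA}^m=c^{[m]}\varphi_A^m$ shows that $\mathcal N$ is a cone. Consider the pairs consisting of a complete flag $(F_i)$ and a matrix with $\varphi F_i\subset F_{i-1}$. They form a vector bundle of rank $g(g-1)/2$ over the flag variety. This bundle maps onto $\mathcal N$, and the map is injective over the regular elements.

(ii) Let $m$ be the lowest exponent occurring in $\varphi^g-\sum\psi_j\varphi^{j-1}$. Then the stable rank is $g-m$. Next take $A'=A+\epsilon B$ with $\epsilon^2=0$. Frobenius kills $\epsilon$, so
$$\varphi_{A'}^je=\varphi^je+\epsilon B(\varphi^{j-1}e)^{(p)}. \tag{2.1}$$
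Now put $j=g$.

(iii) The first identity is the symmetry of $A$. It shows that the nonzero form $x\mapsto w^{(p)}\cdot x$ vanishes on the hyperplane $\operatorname{im}\varphi$. The rest follows. ∎

Let $\Gamma$ be a tree with $g$ vertices. Let $\operatorname{Sym}_\Gamma$ be the space of symmetric matrices $T$, indexed by the vertices, with $T_{ij}=0$ for distinct nonadjacent $i,j$. It has dimension $2g-1$. Put
$$N_\Gamma=\mathcal N\cap\operatorname{Sym}_\Gamma .$$

**Definition 2.2.** An element of $N_\Gamma$ is *good* if it is regular nilpotent, no coordinate of $w$ is zero, and, when $g\ge2$,
$$(\varphi^{g-2}e)^{(p)}\cdot w\ne0 .$$

For $g\ge2$ we have $w^{(p)}\cdot w=0$, so these conditions do not depend on $e$. They define an open subset $U_\Gamma\subset N_\Gamma$. Taking $B$ diagonal in Lemma 2.1(ii), we see that $d\psi_1,\dots,d\psi_g$ are independent on $\operatorname{Sym}_\Gamma$ at a good element. Hence $U_\Gamma$ is smooth, and **a good element lies on only one component of $N_\Gamma$.**

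When $g\ge2$ we choose a leaf $0$ of $\Gamma$. Let $r$ be its neighbour, $\Gamma'=\Gamma\smallsetminus\{0\}$ and $n=g-1$. We view $N_{\Gamma'}$ inside $N_\Gamma$ by adding a zero row and column.

**Lemma 2.3.** *The projection of $N_\Gamma$ to the space $\mathbb A^{g-1}$ of edge entries is finite. Every component of $N_\Gamma$ has dimension $g-1$ and, if $g\geq2$, contains a component of $N_{\Gamma'}$.*

**Proof.** The only nilpotent diagonal matrix is $0$, and $N_\Gamma$ is a cone. So the projection is finite. With Theorem 1.1 this gives the dimension. A component is a cone, so it meets $\{T_{0r}=0\}$ in dimension at least $g-2$. Finally, $N_\Gamma\cap\{T_{0r}=0\}=N_{\Gamma'}$, which has dimension $g-2$. ∎

## 2.2. Some elements in $N_\Gamma$

Let $K\supset k$ be algebraically closed. Let $\Omega=K((z^{\mathbb Q}))$ be the field of Hahn series, with $\operatorname{val}z=1$. It is complete and algebraically closed. Write $x\sim y$ if $x$ and $y$ are nonzero and have the same leading term.

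Fix a good $T'\in N_{\Gamma'}(K)$ and a cyclic vector $e$ with $\theta(e)=1$. Put $w'=\varphi_{T'}^{n-1}e$. A *lift* of $T'$ is an element $T\in N_\Gamma(\Omega)$ such that:

- $T$ is integral and reduces to $T'$;
- $T$ and $T'$ have the same entries on the edges of $\Gamma'$;
- $T_{0r}=z/(w'_r)^p$.

Set
$$\eta=\frac{(p+1)p^{n-1}}{[g]}=\frac{p^2-1}{p^2-p^{1-n}},\qquad\text{so that}\qquad 1-p^{-2}<\eta\le1 .$$

**Lemma 2.4.**

(i) *Every lift $T$ is good, and $e$ is cyclic for it. There is $\zeta\in k$ with $\zeta^{[g]}=(-1)^n$ such that $w=\varphi_T^ne$ satisfies*
$$w_0\sim z,\qquad w_i\sim\zeta z^\eta w'_i\quad(i\in\Gamma'),\qquad w^{(p)}\cdot e\sim\zeta^pz^{p\eta}.$$

(ii) *Two lifts with the same $\zeta$ are equal.*

(iii) *Every component of $N_\Gamma$ containing $T'$ contains a lift of $T'$.*

By (i), $\zeta$ can be read from the kernel of $\varphi_T$:
$$w_r/w_0\sim\zeta z^{\eta-1}w'_r. \tag{2.2}$$

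**Strategy of the proof.** We write $\varphi_T$ in a basis in which it is nearly a companion matrix. Nilpotency then reduces to one equation in one entry, and a single term of that equation dominates. Uniqueness holds because taking $p$-th powers shrinks relative errors.

**Proof.** ***Step 1.*** Consider the affine space of matrices in $\operatorname{Sym}_\Gamma$ that agree with $T'$ on the edges of $\Gamma'$. As coordinates centred at $T'$, take the increments $d_i$ of the diagonal entries and $z=(w'_r)^pT_{0r}$.

Put $E_j=\varphi_T^{j-1}e$. Near $T'$, the vectors $E_1,\dots,E_n,\varepsilon_0$ form a basis. Write
$$\varphi_TE_n=\sum_{j=1}^nh_jE_j+u\varepsilon_0,\qquad \varphi_T\varepsilon_0=\sum_{j=1}^ns_jE_j+a\varepsilon_0 .$$
These coefficients are regular functions vanishing at $T'$. On $z=0$ the matrix is block diagonal. So $u$, the $s_j$ and the coordinates $(E_j)_0$ are divisible by $z$. By (2.1) and Lemma 2.1(iii), to first order we have
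$$u=z,\qquad s_1=z,\qquad a=d_0,\qquad\sum_jh_j\varphi_{T'}^{j-1}e=\sum_{i\in\Gamma'}d_i(w'_i)^p\varepsilon_i .$$
Hence $h_1,\dots,h_n,a,z$ are local coordinates at $T'$.

Now evaluate at a lift and put $h=h_n$. Then $u\sim z$, $s_1\sim z$ and $\operatorname{val}s_j\ge1$. The elements $h_j$ and $a$ have positive valuation. The equation $\varphi_T^2E_n=0$ reads
$$h^pu+u^pa=0,\qquad h^ph_1+u^ps_1=0,\qquad h^ph_j+h_{j-1}^p+u^ps_j=0\quad(2\le j\le n). \tag{2.3}$$
In particular $h\neq0$ and $a\ne0$.

***Step 2.*** Put $b_j=h^{p[j]}h_j$. Then
$$b_1=-u^ps_1,\qquad b_j=-b_{j-1}^p-h^{p^2[j-1]}u^ps_j,\qquad b_n=h^{[g]}.$$
Substituting repeatedly and dividing by $h^{[g]}$ gives
$$1=\sum_{j=1}^n(-1)^{n-j+1}(u^ps_j)^{p^{n-j}}\,h^{-[n-j+2]}. \tag{2.4}$$
Let $\eta_j=(p^2-1)/(p^2-p^{j-n})$, so that $\eta=\eta_1<\dots<\eta_n$. The $j$-th term of (2.4) has valuation at least $[n-j+2](\eta_j-\operatorname{val}h)$, with equality for $j=1$.

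If $\operatorname{val}h<\eta$, all terms have positive valuation. If $\operatorname{val}h>\eta$, the first term has negative valuation, smaller than that of every other term. Both cases contradict (2.4). So $\operatorname{val}h=\eta$ and the first term is $\sim1$. Therefore $h\sim\zeta z^\eta$ with $\zeta^{[g]}=(-1)^n$.

For $j\geq 2$, the inequality $\eta_j>\eta$ is equivalent to $p^2[j-1]\eta+p+1>p^{j-1}(p+1)$. Induction on $j$ now gives $b_j\sim-b_{j-1}^p$ and $\operatorname{val}b_j=p^{j-1}(p+1)$. It follows that
$$\operatorname{val}h_{j-1}^p<p+1,\qquad h^ph_j\sim-h_{j-1}^p\qquad(2\le j\le n). \tag{2.5}$$
In particular $\operatorname{val}h_j>\eta$ for $j<n$. Also, $\zeta$ determines the leading terms of all $h_j$ and of $a$.

***Step 3.*** We have $w=\sum h_jE_j+u\varepsilon_0$, and $E_n$ reduces to $w'$. This gives the three formulas in (i). So $T$ is regular nilpotent and $w$ has no zero coordinate.

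By Lemma 2.1(iii),
$$E_n^{(p)}\cdot w=h_1\,(E_n^{(p)}\cdot e)+\sum_{j=2}^nh_j\,(E_{j-1}^{(p)}\cdot w)+u\,(E_n)_0^p .$$
The first term has valuation $p+1-p\eta$. The terms of the sum have valuation at least $2\eta$, and the last term has valuation at least $p+1$. Since
$$(p+2)\eta>(p+2)(1-p^{-2})\ge p+1,$$
the first term dominates. So $T$ is good, and (i) holds.

***Step 4.*** Suppose two different lifts have the same $\zeta$. For a function $x$, let $\Delta x$ be the difference of its two values, and put $\rho(x)=\operatorname{val}\Delta x-\operatorname{val}x$. Let $\delta$ and $m$ be the minima of $\rho(x)$ and of $\operatorname{val}\Delta x$ over $x\in\{h_1,\dots,h_n,a\}$. By Steps 1 and 2,
$$0<\delta<m<\infty .$$

The functions $u/z$ and $s_j/z$ are power series in $h_1,\dots,h_n,a,z$. So $\Delta u$ and $\Delta s_j$ have valuation at least $1+m$. Since $\rho(x^p)=p\rho(x)$, the first two equations of (2.3) give $\rho(a)>\delta$ and $\rho(h_1)>\delta$.

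For $j\ge2$, (2.5) gives
$$\operatorname{val}\Delta(u^ps_j)\ge p+1+m>\operatorname{val}h_{j-1}^p+\delta .$$
The last equation of (2.3) then gives $\rho(h_j)>\delta$. This contradicts the definition of $\delta$, and (ii) holds.

***Step 5.*** The affine space of Step 1 has codimension $g-2$ in $\operatorname{Sym}_\Gamma$. By Lemma 2.3, a component through $T'$ meets it in a curve through $T'$ that is finite over the $z$-line. A branch of this curve at $T'$ is a point over a finite extension of $K((z))$. Embedding that extension in $\Omega$ gives a lift. ∎

**Corollary 2.5.** *The good elements are dense in $N_\Gamma$.*

**Proof.** This is clear for $g=1$. By induction and Lemma 2.3, every component of $N_\Gamma$ contains a good element of $N_{\Gamma'}$. It then contains a lift, which is good. ∎

## 2.3. The irreducibility of $N_\Gamma$

Let $G_\Gamma=\mu_{p+1}^g$ be the group of diagonal matrices $\lambda$ with $\lambda^{p+1}=1$. Since $\lambda\varphi_T\lambda^{-1}=\varphi_{\lambda T\lambda}$, it acts on $N_\Gamma$ and $U_\Gamma$ by $T\mapsto\lambda T\lambda$. Write $\lambda_i(c)$ for the element with entry $c$ at the vertex $i$ and entries $1$ elsewhere.

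**Lemma 2.6.** *The group $G_\Gamma$ permutes the components of $N_\Gamma$ transitively. If $g\ge3$ is odd, then $\lambda_0(c)$ fixes every component for all $c\in\mu_{p+1}$.*

**Proof.** We use induction on $g$. Let $Z_1,Z_2$ be components. After moving $Z_1$ by $G_{\Gamma'}$, we may assume that both contain the same good $T'\in N_{\Gamma'}(k)$. Choose lifts $T_i\in Z_i$, with constants $\zeta_i$.

Let $\beta\in k^*$ satisfy $\beta^{(p+1)[g]}=1$. Choose a character $\chi:\mathbb Q\to k^*$ with $\chi(1/[g])=\beta$, and let it act on $\Omega$ by $z^\gamma\mapsto\chi(\gamma)z^\gamma$. Apply $\chi$ to $T_1$, and then apply $\lambda_0(\beta^{-[g]})$. The entry at the edge $0r$ is unchanged overall. So the result is a lift of $T'$ lying on $\lambda_0(\beta^{-[g]})Z_1$. By (2.2) its constant is
$$\zeta_1\chi(\eta)=\zeta_1\beta^{(p+1)p^{n-1}} .$$

Since $(\zeta_2/\zeta_1)^{[g]}=1$, we can choose $\beta$ so that this constant is $\zeta_2$. The new lift is then $T_2$, by Lemma 2.4(ii). As $T_2$ is good, $\lambda_0(\beta^{-[g]})Z_1=Z_2$.

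If $g$ is odd, then $[g]\equiv1\pmod{p+1}$. Take $\beta=c^{-1}\in\mu_{p+1}$. The new lift is $T_1$ itself, so $\lambda_0(c)Z_1=Z_1$. ∎

Because $G_\Gamma$ is abelian, all components have the same stabilizer. We denote it by $S_\Gamma$.

**Lemma 2.7.** *If $\Gamma_0\subset\Gamma$ is a subtree with an even number of vertices, then $S_{\Gamma_0}\subset S_\Gamma$.*

**Proof.** For good $T$, both $w$ and $\theta(e)$ depend only on the class $\bar e\in\operatorname{coker}T$. Moreover $\theta(ce)=c^{p^g+1}\theta(e)$. So the pairs $(T,\bar e)$ with $\theta(e)=1$ form an étale $\mu_{p^g+1}$-torsor $\widetilde U_\Gamma\to U_\Gamma$. The group $G_\Gamma$ acts on it by $(T,\bar e)\mapsto(\lambda T\lambda,\lambda\bar e)$.

***Step 1.*** The connected group $\mathbb G_m$ acts on $\widetilde U_\Gamma$ by
$$c\cdot(T,\bar e)=(c^{p^g+1}T,\ c^{-p[g-1]}\bar e).$$
Suppose $g$ is even. Modulo a prime dividing both $[g-1]$ and $p^g+1$ we would have $p\equiv-1$, and hence $[g-1]\equiv1$. So $p[g-1]$ is prime to $p^g+1$. The action therefore includes all deck transformations, and each component of $U_\Gamma$ has irreducible preimage.

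Applied to $\Gamma_0$, this shows that every $\lambda\in S_{\Gamma_0}$ fixes a component of $\widetilde U_{\Gamma_0}$.

***Step 2.*** We can pass from $\Gamma_0$ to $\Gamma$ by adding leaves. So it is enough to prove the following: if $\lambda\in G_{\Gamma'}$ fixes a component of $\widetilde U_{\Gamma'}$, then it fixes a component of $\widetilde U_\Gamma$.

Let $K$ be an algebraic closure of the function field of the given component, and let $(T',\bar e)$ be its generic point. There is $\sigma\in\operatorname{Aut}(K/k)$ with $\sigma(T',\bar e)=\lambda(T',\bar e)$. In particular $\sigma w'=\lambda w'$. Extend $\sigma$ to $\Omega$ coefficientwise.

Choose a lift $T$ of $T'$. Then $\lambda^{-1}\sigma T$ is again a lift, because $\lambda_r^{p+1}=1$. By (2.2) it has the same constant $\zeta\in k$. So it equals $T$.

Choose $c\in\Omega$ with $(T,c\bar e)\in\widetilde U_\Gamma$, and put $\tilde w=\varphi_T^n(ce)$. By Lemma 2.4(i), the leading coefficients of $c$ and of $\tilde w_0$ lie in $k$. The point $\lambda^{-1}\sigma(T,c\bar e)$ differs from $(T,c\bar e)$ by a root of unity. The operation $\lambda^{-1}\sigma$ preserves the leading term of $\tilde w_0$, so this root of unity is $1$.

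Thus $\sigma(T,c\bar e)=\lambda(T,c\bar e)$. The component of the smooth variety $\widetilde U_\Gamma$ through $(T,c\bar e)$ is defined over $k$, so it is fixed by $\lambda$. ∎

**Lemma 2.8.** *If $\Gamma$ is the star with three leaves, then $N_\Gamma$ is irreducible.*

**Proof.** Call the centre $*$ and the leaves $1,2,3$. All sums below run over the leaves. For good $T$, scale the kernel vector so that $w_*=1$, and put $a_i=T_{ii}$. The equation $Tw^{(p)}=0$ says that
$$T_{*i}=-a_iw_i^p,\qquad T_{**}=\sum a_iw_i^{2p}.$$
Each $a_i$ is nonzero because $T$ has rank $3$. Conversely, any nonzero $w_i,a_i$ define in this way a matrix of rank $3$ with $\ker\varphi=kw$. It is nilpotent if and only if $w\in\operatorname{im}\varphi^3$.

We have $\operatorname{im}\varphi=\{x:w^{(p)}\cdot x=0\}$. An element $x$ of this image has the preimage with coordinate $0$ at $*$ and $(x_i/a_i)^{1/p}$ at $i$. Put $v_i=(w_i/a_i)^{1/p}$. Preimages are unique modulo $kw$, so the successive conditions for $w$ to lie in $\operatorname{im}\varphi$, $\operatorname{im}\varphi^2$ and $\operatorname{im}\varphi^3$ are
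$$1+\sum w_i^{p+1}=0,\qquad\sum w_i^pv_i=0,\qquad\sum w_i^{p^2}v_i/a_i=0 .$$
Put $u_i=w_i^{p-1}v_i$. By Corollary 2.5, $N_\Gamma$ is the closure of the image of
$$Y=\Big\{(u_i,w_i)\in\mathbb G_m^6:\ \sum u_i^{p+1}=0,\ \ \sum u_iw_i=0,\ \ \sum w_i^{p+1}=-1\Big\}.$$

The first equation defines an irreducible surface $C$. The fibres of $Y\to C$ have dimension at most $1$, and the components of $Y$ have dimension at least $3$. So every component dominates $C$.

For general $u\in C$, the plane $\sum u_iw_i=0$ has the basis $u^{(p)},u^{(1/p)}$. On this plane,
$$\sum\big(\alpha u_i^p+\beta u_i^{1/p}\big)^{p+1}=\alpha^p\beta\sum u_i^{p^2+1/p}.$$
Hence the general fibre is open in an irreducible curve $\alpha^p\beta=\text{const}\neq0$. So $Y$ is irreducible. ∎

**Theorem 2.9.** *If $\Gamma$ is not a path with an even number of vertices, then $N_\Gamma$ is irreducible.*

**Proof.** We may assume $g\geq3$. By Lemma 2.6 we must show that $S_\Gamma=G_\Gamma$.

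For an edge $ij$, the element $\lambda_i(c)\lambda_j(c)$ acts on the nilpotent variety of that edge as the scalar $c^2$. So it lies in $S_\Gamma$, by Lemma 2.7. Since $\Gamma$ is connected, it now suffices to find one vertex $i$ with $\lambda_i(\mu_{p+1})\subset S_\Gamma$.

If $g$ is odd, a leaf has this property by Lemma 2.6. If $\Gamma$ is not a path, it contains a star with three leaves. Any vertex of that star has the property, by Lemmas 2.7 and 2.8. ∎

**Remark 2.10.** Some exception is needed. For a single edge, $N_\Gamma$ is the union of the $p+1$ lines spanned by the matrices $ww^{\mathsf T}$ with $w=(1,\xi)^{\mathsf T}$ and $\xi^{p+1}=-1$.

# 3. Reduction of the local problem to nilpotent varieties

## 3.1. The linear part of the Hasse–Witt matrix

Let $Y$ be a stable curve of compact type and genus $g\ge2$, whose components have positive genus and superspecial Jacobians. Let $R=k[[x_1,\dots,x_d]]$ be its universal deformation ring. This is taken either as a stable curve or, if $Y\in X_g$, as a hyperelliptic curve.

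In both cases the smoothing parameters of the nodes are part of a coordinate system. Their common zero locus is the product of the deformation spaces of the pointed components. Theorem 1.5 gives a symmetric matrix $T$ over $R$ that vanishes at the closed point. Let $T^{(1)}:k^d\to\operatorname{Mat}_g$ be its linear part.

The next lemma is a weak form of J. Fay's degeneration formula [F73]. We include a proof that works in characteristic $p$.

**Lemma 3.1.** *Let a node with smoothing parameter $t$ separate $Y$ into $Y_1$ and $Y_2$. Then the corresponding off-diagonal block of $T$ is $tS$, where $S$ is nonzero at the closed point.*

**Proof.** It is enough to treat deformations as a stable curve. On $t=0$ the Jacobian is a product, so the block is divisible by $t$.

The universal curve is regular. Hence the Abel map attached to a section extends to all of it [BLR, §8.4, Corollary 6]. On each component of $Y$, it is a translate of the Abel–Jacobi map of that component.

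Suppose $S$ vanishes at the closed point. Restrict to a deformation over $k[t]/(t^2)$ in which the node has equation $xy=t$. Its Jacobian is a product $J_1\times J_2$. The Abel map followed by the first projection gives a morphism $\alpha$ to $J_1$ that contracts $Y_2$ to a point.

Let $x$ be the coordinate on the branch of $Y_1$. Choose a function near $\alpha(Y_2)$ whose pullback $P$ has a simple zero on this branch. Near the node, $P$ is $x$ times a unit. Along $Y_2$ away from the node, $P=tQ$ with $Q$ regular. Since $x=t/y$, the function $Q$ has a simple pole at the node. So a curve of positive genus carries a function with a single simple pole, which is impossible. ∎

**Corollary 3.2.**

(i) *If $Y$ is a tree of elliptic curves with dual graph $\Gamma$, then the image of $T^{(1)}$ is $\operatorname{Sym}_\Gamma$.*

(ii) *Let $Y\in X_3$ consist of an elliptic curve, with index $0$, and a smooth curve of genus $2$, with indices $1,2$. For hyperelliptic deformations, $T^{(1)}$ is an isomorphism onto the space of symmetric matrices $A$ with $\varepsilon_0\cdot Al=0$, for some nonzero $l=(0,l_1,l_2)^{\mathsf T}$.*

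**Proof.** In genus $1$ and $2$, the deformations of a smooth curve are those of its polarized Jacobian. So the deformations that keep all nodes give all diagonal blocks.

In (i), Lemma 3.1 shows that $T_{ij}$ is divisible by the parameter of every edge on the path from $i$ to $j$. So $T_{ij}$ has no linear part if $i,j$ are distinct and nonadjacent. For an edge $ij$, the same lemma then forces the linear part of $T_{ij}$ to be a nonzero multiple of its parameter.

In (ii), take $(l_1,l_2)$ orthogonal to the value of $S$ at the closed point. Both spaces have dimension $5$. ∎

## 3.2. A Newton polygon

Reading the Newton polygon from a cyclic vector is an idea of Oort [O00]. Here we need a criterion that depends only on the leading term of $T$.

**Lemma 3.3.** *Let $g\ge3$, let $O$ be the perfection of $k[[\tau]]$, and let $K$ be its fraction field. Let $T_0$ be a nilpotent symmetric matrix over $O$ whose reduction is good. Then the Dieudonné module $M$ over $K$ defined by (1.1) with $T=\tau T_0$ has Newton polygon $\nu_g^0$.*

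**Proof.** ***Step 1.*** Let $\sigma$ be the Frobenius of $W(K)$. Put $L=W(K)^g$ and $\Phi x=\hat Tx^\sigma$. Then $M=L\oplus VL$, and
$$Fx=\Phi x-V(x^{\sigma^2})\qquad(x\in L).$$
Let $e_1\in W(k)^g$ lift a cyclic vector of the reduction of $T_0$, and put $e_j=\Phi^{j-1}e_1$. The vectors $\hat\tau^{-[j-1]}e_j$, for $1\le j\le g$, form a basis of $W(O)^g$. Also $\hat\tau^{-[g]}\Phi e_g\in pW(O)^g$.

Let $p\gamma$ and $b$ be the coefficients of $e_1$ in $\Phi e_g$ and in $e_{g-1}^{\sigma^2}$. Write $e_g^{\sigma^2}=\sum c_je_j$. Bars will denote reduction modulo $p$. By Lemma 2.1(iii) and Definition 2.2,
$$\bar c_1=0,\qquad\bar b\in\tau^{p^2[g-2]}O^\times,\qquad\bar\gamma\in\tau^{[g]}O,\qquad\bar c_2\in\tau^{p^2[g-1]-1}O .$$
We have $[g]>p^2[g-2]$ and $p^2[g-1]-1>p^3[g-2]$. Hence
$$\kappa:=(\gamma-b)^\sigma-c_2$$
is nonzero modulo $p$.

***Step 2.*** Put $y_j=Ve_j$. Assign the following weights:

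- $(j-1)/g$ to $e_j$;
- $1-1/g$ to $y_1$;
- $1$ to each of $y_2,\dots,y_g$, and to $p$.

The weight of an element of $M$ is the least weight of its terms in the basis $(e_j,y_j)$. We have $Fy_j=pe_j$. Up to terms of higher weight,
$$Fe_j\equiv e_{j+1}\ \ (j\le g-2),\qquad Fe_{g-1}\equiv e_g-b^{\sigma^{-1}}y_1,\qquad Fe_g\equiv p\gamma e_1-\sum_{j\ge2}c_j^{\sigma^{-1}}y_j .$$
So $F$ raises weights by at least $1/g$. Composing these formulas gives $F^ge_2\equiv p\kappa e_2$ modulo weight greater than $1+1/g$.

Since $\kappa$ is a unit of $W(K)$, the element $F^{gm}e_2$ has weight exactly $m+1/g$ for all $m$. The least slope of $M$ is therefore $1/g$. It has multiplicity at least $g$, and by symmetry so does $1-1/g$. ∎

## 3.3. Branches of the strata

Let $V_f\subset\operatorname{Spec}R$ be the locus of $p$-rank at most $f$. Let $B$ be the blow-up of $\operatorname{Spec}R$ at its closed point, with exceptional divisor $\mathbb P=\mathbb P^{d-1}$.

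On the chart where $x_i$ defines $\mathbb P$, the matrix $T/x_i$ is regular. The loci where these matrices have stable rank at most $f$ glue to a closed set $\widetilde V_f\subset B$. Away from $\mathbb P$ it agrees with $V_f$, and
$$\widetilde V_0\cap\mathbb P=\mathbb P(C),\qquad C=(T^{(1)})^{-1}(\mathcal N).$$

Suppose that $\dim C=d-g\ge1$. Then $\mathbb P(C)$ has codimension $g+1$ in $B$. By Theorem 1.1, the components of $\widetilde V_0$ have codimension at most $g$, so none of them lies in $\mathbb P$. Each of them meets the Cartier divisor $\mathbb P$, because $B$ is proper over $R$. We conclude:

$(\ast)$ *The components of $\widetilde V_0$ are the strict transforms of the components of $V_0$. Each contains a component of $\mathbb P(C)$.*

**Proposition 3.4.** *Let $Y$ be a tree of supersingular elliptic curves with dual graph $\Gamma$, and let $V$ be a component of $V_0$.*

(i) *The generic point of $V$ has $a$-number $1$ and Newton polygon $\nu_g^0$.*

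(ii) *For each $f$, exactly one component of $V_f$ contains $V$.*

(iii) *If $\Gamma$ is not a path with an even number of vertices, then $V=V_0$.*

**Proof.** By Corollary 3.2(i), $C$ is the product of $N_\Gamma$ with a vector space, and it has dimension $d-g$. By $(\ast)$ and Corollary 2.5, the strict transform of $V$ contains a closed point $b\in\mathbb P$ at which $T/x_i$ is good.

Apply Lemma 2.1(ii) to $T/x_i$ at $b$. The radial direction in $k^d$ is killed by the $d\psi_j$, so these differentials are independent on $\mathbb P$. Hence $x_i,\psi_1,\dots,\psi_g$ are part of a regular system of parameters at $b$.

It follows that each $\widetilde V_f$ is regular at $b$. So only one of its components passes through $b$, which gives (ii). It also follows that there is an arc $\operatorname{Spec}k[[\tau]]\to\widetilde V_0$ through $b$ with $x_i=\tau$. At its generic point $T$ has corank $1$. For $g\ge3$ the Newton polygon there is $\nu_g^0$ by Lemma 3.3, and for $g=2$ no other polygon is possible. Semicontinuity gives (i).

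In case (iii), $\mathbb P(C)$ is irreducible by Theorem 2.9. By $(\ast)$, every component of $\widetilde V_0$ passes through $b$. So there is only one. ∎

The Fermat curve in the next proof is familiar from the supersingular locus in dimension three [LO98].

**Proposition 3.5.** *Let $Y$ be as in Corollary 3.2(ii), and let $t$ be the parameter of its node. Then some component of $V_0$ contains all of $V_0\cap\{t=0\}$.*

**Proof.** On $t=0$, the entries of the diagonal blocks of $T$ are coordinates. By Remark 2.10, $V_0\cap\{t=0\}$ consists of $p+1$ formal lines, with directions
$$w_\xi w_\xi^{\mathsf T},\qquad w_\xi=(0,1,\xi)^{\mathsf T},\quad\xi^{p+1}=-1 .$$
The same lines make up $C\cap\{t=0\}$. So $\dim C=2$ and $(\ast)$ applies.

For $w=(w_0,1,w_2)^{\mathsf T}$ on the irreducible curve $w^{(p)}\cdot w=0$, put $w^\dagger=w^{(p^2)}$ and
$$A(w)=w^\dagger (w^\dagger)^{\mathsf T}-w_0^{p^2-1}\,\frac{l\cdot w^\dagger}{l\cdot w}\;ww^{\mathsf T}.$$
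Then $\varepsilon_0\cdot A(w)l=0$. The map $\varphi_{A(w)}$ has image in the span of $w$ and $w^\dagger$. It sends $w^\dagger$ into $kw$, and it kills $w$. Hence $A(w)\in C$.

The fraction is regular at $w_\xi$. This is clear if $l\cdot w_\xi\ne0$. Otherwise we may take $l=(0,\xi,-1)^{\mathsf T}$. Since $\xi^{p^2}=\xi$, the fraction is then $(l\cdot w)^{p^2-1}$. In both cases $A(w_\xi)=w_\xi w_\xi^{\mathsf T}$.

So one irreducible subset of $\mathbb P(C)$ contains all $p+1$ directions. Let $\widetilde V$ be a component of $\widetilde V_0$ containing it. At each of the $p+1$ points, $\widetilde V$ meets the strict transform of $\{t=0\}$ in dimension at least $1$. This intersection has only finitely many points on $\mathbb P$. So it contains the strict transform of the formal line through each of them. ∎

# 4. The strata $\mathcal H_g^f$ are irreducible

## 4.1. Tree points

A *tree point* of $X_g$ is a tree of $g$ supersingular elliptic curves. Each vertex has four *flags*, one for each ramification point, and a flag is either a label or the end of an edge. A tree point is given by its *shape*, that is, the tree with its labels, together with a supersingular point of $X_1$ at each vertex.

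A subtree with $m$ vertices has $2m+2$ outgoing flags, so it defines a tree point of $X_m$. An *$m$-move* replaces it by any other tree point of $X_m$.

**Lemma 4.1.** *For $g\ge2$, any two tree points of $X_g$ are joined by a sequence of $2$-moves.*

**Proof.** Moves that keep the shape allow us to change the elliptic curves freely. So it is enough to connect the shapes. A $2$-move can exchange any two outgoing flags at the two ends of an edge.

Suppose the labels $1$ and $2$ lie on different vertices. Take the neighbour of the vertex of $2$ in the direction of $1$. Exchange $2$ with an outgoing flag of this neighbour that does not lead to $1$. This brings $2$ closer to $1$, so eventually they lie on one vertex.

We can bring $3$ to that vertex in the same way, because at most two of the three outgoing flags lead to $1$ or $2$. The vertex is now a leaf. Treat it as a single new label and use induction on $g$. ∎

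We shall use the following consequence of flatness. Let $Y\in X_g$ have deformation ring $R$. A component of $X_g^f$ through $Y$ pulls back to a nonempty union of components of $V_f$. The pullbacks of distinct components have no component in common.

## 4.2. Genus three

**Proposition 4.2.** *The locus $X_3^0$ is irreducible.*

**Proof.** By Proposition 3.4(iii), each tree point lies on exactly one component. By Theorem 1.2, every component contains a tree point. In view of Lemma 4.1, it remains to show that a $2$-move does not change the component.

The two tree points of a $2$-move lie in $\iota(X_2^0)$, where $\iota:X_2\to X_3$ attaches a fixed supersingular elliptic tail. Let $W$ be a component of $X_2^0$. It contains a tree point, so $\iota(W)$ lies on exactly one component $Z(W)$ of $X_3^0$.

Suppose distinct components $W$ and $W'$ meet. By Theorem 1.4 they meet at a superspecial point. If it is a tree point, then $Z(W)=Z(W')$ by uniqueness. Otherwise it is a smooth superspecial curve. Proposition 3.5 then gives a component of $X_3^0$ containing both $\iota(W)$ and $\iota(W')$, so again $Z(W)=Z(W')$.

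Since $X_2^0$ is connected, $Z(W)$ does not depend on $W$. ∎

## 4.3. The irreducibility of $\mathcal H_g^f$

**Theorem 4.3.** *Let $p$ be odd, $g\ge3$ and $0\le f\le g$. Then $X_g^f$ and $\mathcal H_g^f$ are irreducible.*

**Proof.** ***Case 1: $f=0$.*** Let $Z$ be a component of $X_g^0$, and let $Y\in Z$ be a tree point. A subtree with three vertices determines a clutching map
$$X_3\times X_1^{g-3}\longrightarrow X_g .$$
The source has dimension $g+2$, and $Z$ has codimension $g$. By Theorem 1.1, the preimage of $Z$ has dimension at least $2$ at $Y$.

The preimage of $X_g^0$ is $X_3^0\times(X_1^0)^{g-3}$. By Proposition 4.2 this is a disjoint union of irreducible surfaces. So $Z$ contains the image of the whole surface through $Y$. In other words, the set of tree points of $Z$ is closed under $3$-moves.

Every $2$-move is a $3$-move, since $g\ge3$. By Lemma 4.1, every component of $X_g^0$ contains every tree point. If $g=3$, choose any tree point. If $g\ge4$, choose one whose tree has a vertex of degree $3$. By Proposition 3.4(iii), only one component passes through it. Hence $X_g^0$ is irreducible.

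***Case 2: $f>0$.*** Let $Z$ be a component of $X_g^f$. We first show, as in [AP11], that $Z$ contains $X_g^0$.

By Theorem 1.2, $Z$ contains a tree of elliptic curves with exactly $f$ ordinary vertices. Its preimage under the clutching map $X_1^g\to X_g$ has dimension at least $f$ at this point. Near the point, the other $g-f$ factors must stay supersingular. So the $f$ ordinary factors vary freely, and $Z$ contains a point of $p$-rank $0$.

Applying Theorem 1.3 at most $f$ times gives $\dim(Z\cap X_g^0)\ge g-1$. By Case 1, $Z\supset X_g^0$.

Now fix a tree point and a component $V$ of its locus $V_0$. The pullback of $Z$ contains $V$. So it contains the unique component of $V_f$ given by Proposition 3.4(ii). This determines $Z$, and therefore $X_g^f$ is irreducible.

In both cases, $\mathcal H_g^f$ is the image of a dense open part of $X_g^f$. ∎

**Theorem 4.4.** *Let $g\ge3$ and $0\le f<g$. For odd $p$, the generic point of $\mathcal H_g^f$ has $a$-number $1$ and Newton polygon $\nu_g^f$. For every $p$, the same holds for each component of $\mathcal M_g^f$.*

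**Proof.** First let $f=0$, and allow $g\ge2$. The closure of each component contains a tree of supersingular elliptic curves, by Theorem 1.2 or by [FG04, Lemma 2.5]. So Proposition 3.4(i) applies. The corresponding statement in genus $1$ is trivial.

Now let $f>0$. We claim that the closure of the component contains a curve made by joining an ordinary curve of genus $f$ to a generic curve of a $p$-rank zero component in genus $g-f$. For $\mathcal H_g^f$ this follows from Theorem 4.3. For $\mathcal M_g^f$ it is [AP08, Proposition 3.4].

That curve has $a$-number $1$ and Newton polygon $\nu_g^f$. These are the least $a$-number and the lowest polygon possible in $p$-rank $f<g$. The theorem follows by semicontinuity. ∎

**Remark 4.5.**

1. Together with the known case of genus $2$, Theorem 4.3 answers [BDGPY, Question 5.2] positively. It answers [BDGPY, Question 5.4] negatively for every $g\ge3$.
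2. The irreducibility of $X_g^f$ means that the monodromy group of the Weierstrass points over $\mathcal H_g^f$ is the full symmetric group $S_{2g+2}$.
3. For every odd $p$ and every $g\ge3$, there is a smooth hyperelliptic curve over $\overline{\mathbb F}_p$ with slopes $1/g$ and $(g-1)/g$.
4. The hypotheses of Theorem 4.3 are needed. The stratum $\mathcal H_2^0$ is reducible for large $p$. In characteristic $2$, the components of $\mathcal H_g^f$ are indexed by partitions [PZ12].
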